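\documentclass[leqno,a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Cons}[Thm]{Construction}
\newtheorem{Ques}[Thm]{Question}
\renewcommand{\qedsymbol}{\textbf{q.e.d.}}
\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\Fp}{\mathfrak{p}}
\newcommand{\FH}{\mathfrak{H}}
\newcommand{\ta}{{}^{\tau}\!}
\newcommand{\St}{\mathrm{St}}
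\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\ch}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Isog}{Isog}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Bloch's conjecture for Hecke correspondences\\ on Drinfeld modular surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We show that a Hecke correspondence on a moduli surface of Drinfeld modules of rank three annihilates the Albanese kernel as soon as it annihilates transcendental cohomology. As a consequence, we attach a Chow motive of rank three to every cuspidal automorphic representation of $\GL_3$ over a function field which is Steinberg at some place. We also deduce Parshin's conjecture for the reductions of these surfaces. \\

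\noindent Keywords: Chow motives, Bloch's conjecture, Parshin's conjecture, Drinfeld modular varieties, converse theorem.
\end{abstract}

\noindent {\footnotesize Math.\ Subj.\ Class.\ (2020) numbers: 14C15 (11F70, 11G09, 14C25, 19E15).}

\tableofcontents

\section{Introduction}

This article proves Bloch's conjecture for the Hecke correspondences on Drinfeld modular surfaces, for any global function field and any level. \\

Let $Y$ be a smooth projective surface over a field. Bloch's conjecture \cite[Lecture~1]{Bl} predicts that a correspondence acting as zero on the \emph{transcendental cohomology} $H^2_{tr}(Y)$ acts as zero on the \emph{Albanese kernel} of $Y$, up to torsion. In the language of \cite{KMP}, the endomorphisms of the \emph{transcendental motive} $t_2(Y)$ should be detected by cohomology. For the identity correspondence of a complex surface, which is the case $p_g = 0$, a proof has recently appeared in \cite{O}. If the motive of $Y$ is of Abelian type, then Kimura's theorem \cite{Ki} shows that the correspondences in question are at least nilpotent. Neither result applies to a surface with non-zero $H^2_{tr}$ whose motive is not known to be finite-dimensional. \\

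The problem matters for the construction of motives of automorphic forms. On a modular curve, Hecke operators act through the Jacobian, and so cut out Chow motives. In higher dimension, the Hecke operator which ought to project onto an eigenspace is \emph{a priori} idempotent only in cohomology. This is why \cite{Sch} attaches Grothendieck motives, rather than Chow motives, to newforms of higher weight. Over a function field $F$, the Galois representations attached to cusp forms on $\GL_r$ were found by Laumon \cite{La} in the cohomology of Drinfeld modular varieties, for forms which are Steinberg at a place $\infty$, and by L.~Lafforgue \cite{Lf} in general. For $r \ge 3$, these results do not provide Chow motives. \\

We treat the case $r = 3$, where the modular varieties $M_K$ are affine surfaces. Our main result is Theorem~\ref{main}. It says that for an element $f$ of the Hecke algebra of level $K$,
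\[
f = 0 \ \text{on} \ H^2_{tr}(M_K) \quad \Longleftrightarrow \quad f = 0 \ \text{on} \ t_2(M_K) \; .
\]
No assumption on finite-dimensionality is made.

The transcendental motive does not see the boundary: in order to prove a relation between its endomorphisms, one may replace the surface by any dense open subset. In particular, no modular compactification of $M_K$ is needed. This is recalled in Section~\ref{S2}. \\

The relations are produced in Section~\ref{S3}. The isogenies of bounded degree between two Drinfeld modules are the zeroes of a section of a vector bundle. From this we derive a \emph{Poisson formula} modulo rational equivalence (Proposition~\ref{poisson}). It implies that the Hecke operators on $t_2(M_K)$ satisfy the functional equations of Godement and Jacquet, for all twists by characters (Theorem~\ref{FE}). The closest earlier statement is the modularity of higher theta series for unitary shtukas on the generic fibre, proved by Feng, Yun and Zhang in cohomology \cite{FYZ}, and by Feng and Khan in Chow groups \cite{FK}. The idea of Poisson summation for special cycles is theirs. Our formula is an analogue for linear groups, and its proof uses a single blow-up in place of their sheaf-theoretic Fourier transform. \\

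For $\GL_3$, twists by characters suffice to recognize cusp forms, by the converse theorem of Jacquet, Piatetski-Shapiro and Shalika \cite{JPS1}. That theorem concerns irreducible representations whose Euler product converges. The modules furnished by Chow groups are not known in advance to be admissible, or semi-simple, or to obey any estimate. In Section~\ref{S4}, we adapt the method of \cite{JPS1} to arbitrary smooth modules (Theorem~\ref{converse}), and complete the proof of Theorem~\ref{main}. \\

Section~\ref{S5} contains two applications. First, $t_2(M_K)$ is a direct sum of Chow motives of rank three attached to cusp forms (Theorem~\ref{motives}). Second, let $S$ be a smooth projective surface over a finite field, which is dominated by the reduction of $M_K$ at a prime not dividing the level. Then
\[
K_i(S) \otimes_\BZ \BQ = 0 \quad \text{for all} \quad i > 0
\]
(Theorem~\ref{parshin}), as predicted by \emph{Parshin's conjecture}. That conjecture is known for curves \cite{H}. As far as we know, the surfaces treated in the literature have motives of Abelian type; see \cite{So,Ge,K,Gr}. \\

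{\bf Conventions}: We fix a smooth, projective, geometrically connected curve $X$ of genus $g_X$ over $\BF_q$, with function field $F$, and a place $\infty$ of degree $d$. We put $A = \Gamma(X - \infty, \CO_X)$, and write $\BA = F_\infty \times \BA_f$ for the ad\`eles, and $\widehat{A} \subset \BA_f$ for the completion of $A$. We put $G = \GL_3$ and $G_f = G(\BA_f)$. The \emph{degree} of $g \in G_f$ is defined by $|\det g| = q^{-\deg g}$. The Steinberg representation of $G(F_\infty)$ is denoted by $\St$.

A non-trivial character $\psi_0$ of $\BF_q$ and a non-zero rational differential $\omega$ on $X$ are fixed. They define the character $\psi(a) = \psi_0(\sum_v \tr \mathrm{Res}_v (a \omega))$ of $F \backslash \BA$. Fourier transforms on central simple algebras are taken with respect to $\psi(\tr xy)$, and additive Haar measures are self-dual. The letter $\chi$ denotes a character of finite order of $F^\times \backslash \BA^\times$.

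For an $\BF_q$-scheme $B$, we write $\ta(\,\cdot\,)$ for pull-back along the $q$-Frobenius of $B$, on $B$ as well as on $X \times_{\BF_q} B$. Chow groups and Chow motives have rational coefficients, extended to $\bar{\BQ}$ or $\BC$ when necessary. Correspondences act by push-forward, on cycles and on cohomology. Cohomology is geometric $\ell$-adic cohomology, for a prime $\ell \nmid q$, and $\bar{\BQ}_\ell$ is identified with $\BC$.

\section{Hecke action on the transcendental motive}
\label{S2}

Let $Y$ be a smooth surface over a field, not necessarily proper or connected. Purely inseparable extensions do not change the category of Chow motives, so we may assume that $Y$ has a smooth projective compactification $\bar{Y}$. We need the following facts from \cite[Sect.~7.2--7.5]{KMP}. The motive of $\bar{Y}$ is the direct sum of a Chow motive $t_2(Y)$ and of direct factors of Tate twists of motives of curves. The cohomology of $t_2(Y)$ is the orthogonal complement $H^2_{tr}(Y) \subset H^2(\bar{Y})$ of the divisor classes. Its Chow group of zero-cycles, over any extension field, is the Albanese kernel. Morphisms $t_2(Y) \to t_2(Y')$ are the classes in $\ch_2(\bar{Y} \times \bar{Y}')$, modulo the cycles which fail to dominate one of the factors. By localization, this means that
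\begin{equation} \label{hom}
\Hom \bigl( t_2(Y), t_2(Y') \bigr) = \varinjlim_{U,U'} \ch_2(U \times U') \; ,
\end{equation}
where $U \subset Y$ and $U' \subset Y'$ run through the dense open subsets. Correspondences which are finite over both factors compose in the usual way. \\

Drinfeld $A$-modules of rank three over an $F$-scheme $B$ correspond, contravariantly, to \emph{elliptic sheaves} \cite{D3,BS}. An elliptic sheaf $\CE$ is an increasing chain $(\CE_i)_{i \in \BZ}$ of vector bundles of rank three on $X \times B$, with compatible injections $t : \ta\CE_i \to \CE_{i+1}$, subject to the following conditions.
\begin{enumerate}
\item[(1)] $\CE_{i+3d} = \CE_i(\infty)$, and $\CE_{i+1}/\CE_i$ is a line bundle on a section of $\infty \times B \to B$.
\item[(2)] The cokernel of $t$ is a line bundle on the graph $\Gamma$ of $B \to \mathrm{Spec}\, F \to X$.
\item[(3)] The fibres of $\CE_0$ have Euler characteristic zero.
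\end{enumerate}
A \emph{homomorphism} $h : \CE \to \CE'$ is a map $\CE_0 \to \CE'_0$ commuting with $t$, which is allowed to have poles along a divisor of $X$. If it is non-zero at every point of $B$, then it is invertible, and is called a \emph{quasi-isogeny}.

The $t$-invariants in the completions of $\CE_0$ at the finite places form an \'etale local system $T\CE$ of free $\widehat{A}$-modules of rank three. In what follows, $K \subset G(\widehat{A})$ is the principal congruence subgroup of a non-zero proper ideal $N$ of $A$. Elliptic sheaves together with a $K$-orbit of isomorphisms $\eta : \widehat{A}^3 \to T\CE$ are classified by a smooth affine surface $M_K$ over $F$, the \emph{Drinfeld modular surface} \cite[Sect.~5]{D1}, \cite[Chap.~1]{La}.

A quasi-isogeny $h$ between two points of $M_K$ has a \emph{matrix} $\eta'^{-1} h \eta \in K \backslash G_f / K$. For a finite union $C$ of double cosets, the quasi-isogenies with matrix in $C$ form a scheme
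\[
\Isog(C) \longrightarrow M_K \times_F M_K \; ,
\]
which is finite and \'etale over both factors. Let $\FH_K$ be the Hecke algebra of complex functions with finite support on $K \backslash G_f / K$. Sending the characteristic function of $C$ to the cycle of $\Isog(C)$ gives a morphism of algebras
\[
T : \FH_K \longrightarrow \End \bigl( t_2(M_K) \bigr) \otimes_\BQ \BC \; .
\]

\begin{Def}
Denote by $\CA$ the set of cuspidal automorphic representations $\Pi = \Pi_\infty \otimes \Pi_f$ of $G(\BA)$ with $\Pi_\infty \cong \St$.
\end{Def}

The set $\CA$ is stable under passage to the contragredient. For given $K$, only finitely many of its elements satisfy $\Pi_f^K \ne 0$.

\begin{Thm} \label{main}
For $f \in \FH_K$, the following are equivalent.
\begin{enumerate}
\item[(a)] $T(f) = 0$.
\item[(b)] $T(f)$ annihilates the Albanese kernel of $\bar{M}_K$, tensored with $\BC$, over every extension field.
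\item[(c)] $T(f)$ annihilates $H^2_{tr}(M_K)$.
\item[(d)] $f$ annihilates $\Pi_f^K$, for all $\Pi \in \CA$.
\end{enumerate}
\end{Thm}

The substance of the theorem is the implication (d)~$\Rightarrow$~(a), which is proved at the end of Section~\ref{S4}. For the other implications, recall Laumon's theorem \cite[Chap.~12]{La}: for $\Pi \in \CA$, the $\Pi_f$-isotypic part of the virtual representation
\[
\sum_n (-1)^n \varinjlim_K H^n_c(M_K)
\]
is $\Pi_f \otimes \sigma(\Pi)$, where $\sigma(\Pi)$ is the three-dimensional Galois representation corresponding to $\Pi$. We use this to normalize the Langlands correspondence. By \cite[Thm.~VI.9, Thm.~VI.10, Cor.~VII.5]{Lf}, the representation $\sigma(\Pi)$ is irreducible, pure of weight two, and has infinite monodromy at $\infty$.

\begin{Lem} \label{occurs}
The natural map $H^2_c(M_K) \to H^2_{tr}(M_K)$ is surjective and $\FH_K$-equivariant. If $\Pi \in \CA$ and $\Pi_f^K \ne 0$, then $\Pi_f^K \otimes \sigma(\Pi)$ is a constituent of $H^2_{tr}(M_K)$.
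\end{Lem}

\begin{proof}
The image of $H^2_c(M_K)$ in $H^2(\bar{M}_K)$ is the orthogonal complement of the boundary curves, and so contains $H^2_{tr}$. Equivariance can therefore be checked by pairing with classes from $H^2_c$, where it is clear.

As $H^0_c = 0$, and $H^4_c$ has weight four, $\Pi_f^K \otimes \sigma(\Pi)$ is a constituent of $H^2_c$. The constituents of the kernel of our map come from $H^1$ of the boundary, which has weights at most one, or from divisor classes, which have finite monodromy. None of them is $\sigma(\Pi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, except for {\rm (d)~$\Rightarrow$~(a)}]
Clearly (a) implies (b) and (c). By Lemma~\ref{occurs}, (c) implies (d). Assume (b), and apply it to the $t_2$-components of the generic points of $M_K$. We find that $T(f)$ is represented by a cycle whose class vanishes on $U \times \bar{M}_K$, for a dense open subset $U$. Now (a) follows from \eqref{hom}.
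\end{proof}

\begin{Cons} \label{module}
Fix $K$. For principal congruence subgroups $K'' \subset K' \subset K$, the map $M_{K''} \to M_{K'}$ is a Galois covering with group $K'/K''$. Put
\[
\CV_K := \varinjlim_{K'} \Hom \bigl( t_2(M_K), t_2(M_{K'}) \bigr) \otimes_\BQ \BC \; ,
\]
the limit being taken along pull-backs. The morphisms $T$ of the various levels make $\CV_K$ a smooth representation of $G_f$, whose $K'$-invariants are the term of index $K'$. The central subgroup $F^\times$ acts trivially. An element $f \in \FH_K$ sends the identity of $t_2(M_K)$ to $T(f)$.
\end{Cons}

\section{A Poisson formula modulo rational equivalence}
\label{S3}

We shall show that the representations $\CV_K$ have the property described by the next definition. Let $(\pi,\CV)$ be a smooth representation of $G_f$, and $\Phi$ a Schwartz function on $\Mat_3(\BA_f)$. For $n \in \BZ$, put
\begin{align*}
a_n &:= \int_{\deg g = n} \Phi(g) \, \chi(\det g) \, \pi(g) \, dg \; , \\
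b_n &:= \int_{\deg g = n} \widehat{\Phi}(g) \, \chi^{-1}(\det g) \, \pi(g^{-1}) \, dg \; .
\end{align*}
The integrands have compact support in $G_f$, and vanish for $n \ll 0$. The zeta integrals of \cite{GJ} thus make sense as formal series of operators:
\[
Z(\Phi,\chi,s) := \sum_n a_n q^{-n(s+1)} \; , \qquad Z^\vee(\Phi,\chi,s) := \sum_n b_n q^{-n(2-s)} \; .
\]
Write $L_\infty(s) := L(s,\St \otimes \chi_\infty)$, expanded in powers of $q^{-s}$, and
\[
L^\vee_\infty(s) := \varepsilon(s,\St \otimes \chi_\infty,\psi_\infty) \, L(1-s,\St \otimes \chi_\infty^{-1}) \; ,
\]
expanded in powers of $q^s$. Recall that $L_\infty(s) = (1 - \chi_\infty(\varpi_\infty) q^{-d(s+1)})^{-1}$ if $\chi_\infty$ is unramified, and that $L_\infty(s) = 1$ otherwise.

\begin{Def} \label{defFE}
The representation $\CV$ \emph{satisfies the functional equations} if $F^\times$ acts trivially, and if for all $\Phi$ and $\chi$, the identity
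\[
L_\infty(s) \, Z(\Phi,\chi,s) = L^\vee_\infty(s) \, Z^\vee(\Phi,\chi,s)
\]
holds coefficient by coefficient.
\end{Def}

This property passes to sub-quotients.

\begin{Thm} \label{FE}
The representations $\CV_K$ satisfy the functional equations.
\end{Thm}

The proof rests on two statements in intersection theory. Let $B$ be an integral scheme of dimension $n$, of finite type over a field containing $\BF_q$. Let $Q$ be a finite-dimensional $\BF_q$-vector space, and put $Q_B := Q \otimes \CO_B$, so that $\ta Q_B = Q_B$. Let $V \subset V' \subset Q_B$ be sub-bundles of ranks $e$ and $e+c$, with $c \ge 1$, such that $\ta V \subset V'$.

For $x \in Q$, denote by $Z_x \subset B$ the zero scheme of the section $x$ of $Q_B/V$. For $y \in Q^\vee$, denote by $Z^y \subset B$ the zero scheme of the linear form $y$ on $V$. Chern classes $c(\,\cdot\,)$ and Segre classes $s(\,\cdot\,,\,\cdot\,)$ are as in \cite{Fu}.

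\begin{Lem} \label{euler}
In $\ch_{n-c}(B)$, we have
\[
\sum_{x \in Q} \bigl\{ c(V'/V) \cap s(Z_x,B) \bigr\}_{n-c} = q^e \, c_c(V'/\ta V) \cap [B] \; .
\]
\end{Lem}

\begin{proof}
Let $p : P \to B$ be the bundle of lines in $V \oplus \CO_B$. Denote by $v$ and $z$ the tautological sections of $V(1)$ and $\CO(1)$, and consider the section $z^{q-1} v - \ta v$ of $V'(q)$. It has no zero on the divisor $z = 0$, since $\ta v$ does not vanish there. The complement of that divisor is the total space of $V$. On it, the zero scheme is given by $v = \ta v$, and so is the disjoint union of the $Z_x$.

As $V \to B$ is smooth, $s(Z_x,V) = c(V)^{-1} \cap s(Z_x,B)$ \cite[Ex.~4.2.6]{Fu}. By \cite[Prop.~6.1~(a), Prop.~14.1]{Fu}, the left hand side of our formula is thus the direct image of the top Chern class of $V'(q)$. Since $c_i(\ta V) = q^i c_i(V)$, this direct image equals
\[
\sum_i q^{e+c-i} \, c_i(V') \, s_{c-i}(V) \cap [B] = q^e \, \bigl\{ c(V') \, c(\ta V)^{-1} \cap [B] \bigr\}_{n-c} \; . \qedhere
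\]
\end{proof}

\begin{Prop} \label{poisson}
Assume that $B$ is smooth, that $V' = V + \ta V$, and that the bundles $V'/V$ and $V'/\ta V$ are trivial. Assume also that for $x \ne 0$ and $y \ne 0$, the schemes $Z_x$ and $Z^y$ are smooth of pure codimension $c$, or empty. Then for any function $\Phi : Q \to \BC$,
\[
\sum_{x \ne 0} \Phi(x) \, [Z_x] = (-1)^c \frac{q^e}{|Q|} \sum_{y \ne 0} \Bigl( \sum_{x \in Q} \Phi(x) \psi_0(y(x)) \Bigr) [Z^y]
\]
in $\ch_{n-c}(B) \otimes \BC$.
\end{Prop}

\begin{proof}
Put $[Z_0] := 0$ and $[Z^0] := 0$. Then $[Z_x]$ is the component of dimension $n-c$ of $s(Z_x,B)$, for all $x$. Lemma~\ref{euler} gives
\begin{equation} \label{sumall}
\sum_{x \in Q} [Z_x] = 0 \; .
\end{equation}

Fix $y \ne 0$, and let $I = y(V)$ be the ideal of $Z^y$. The ideal $y(\ta V)$ is generated by $q$-th powers of elements of $I$. Hence $y(V') = I$. Let $\beta : \tilde{B} \to B$ be the blow-up of $I$, with exceptional divisor $E$. The form $y$ maps $\beta^* V$ and $\beta^* V'$ onto $\CO(-E)$. Denote the kernels by $\tilde{V} \subset \tilde{V}'$. They are sub-bundles of $Q_{\tilde{B}}$ of ranks $e-1$ and $e-1+c$, and $\ta \tilde{V} \subset \tilde{V}'$. The bundle $\tilde{V}'/\tilde{V}$ is trivial, and
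\[
c(\tilde{V}'/\ta \tilde{V}) = \frac{1-qE}{1-E} \; .
\]
The component of degree $c$ of this class is $(1-q)E^c$. Its direct image is $(-1)^c (q-1) [Z^y]$.

Let $\tilde{Z}_x$ be the schemes attached to $\tilde{V}$. If $y(x) \ne 0$, then $\tilde{Z}_x$ is empty. We claim that $\tilde{Z}_x = \beta^{-1}(Z_x)$ if $y(x) = 0$. One inclusion is obvious. For the other, let $J$ be the ideal of $Z_x$, and work in the local ring of a point of $Z_x$. Write $x = v + w$, with $v \in V$ and $w \in J Q_B$. Since $x = \ta x$,
\[
v - \ta v \in V' \cap J Q_B = J V' \; .
\]
Applying $y$, we get $y(v) - y(v)^q \in JI$. But $y(v) = -y(w) \in J$, so $1 - y(v)^{q-1}$ is a unit, and $y(v) \in JI$. This says that the restriction of $x$ to $\beta^{-1}(Z_x)$ is a section of $\tilde{V}$, as claimed.

Apply Lemma~\ref{euler} on $\tilde{B}$, and use birational invariance of Segre classes \cite[Prop.~4.2]{Fu}. The result is
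\begin{equation} \label{sumker}
\sum_{y(x) = 0} [Z_x] = (-1)^c q^{e-1} (q-1) [Z^y] \; .
\end{equation}
We have $Z_{\lambda x} = Z_x$ for $\lambda \in \BF_q^\times$. Averaging over $\lambda$, we deduce from \eqref{sumall} and \eqref{sumker} that
\[
\sum_{x \in Q} \psi_0(y(x)) \, [Z_x] = \frac{q}{q-1} \sum_{y(x) = 0} [Z_x] = (-1)^c q^e [Z^y] \; .
\]
By \eqref{sumall}, this also holds for $y = 0$. Fourier inversion on $Q$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{FE}]
Fix $\Phi$ and $\chi$. It suffices to prove the identity in $\End(t_2(M_{K'})) \otimes \BC$, for every level $K'$ under which $\Phi$ and $\chi \circ \det$ are bi-invariant. Extension of the base field is injective on Chow groups, so we may work with $M := M_{K'} \otimes_F \bar{F}$. \\

\emph{Step 1: the test function at $\infty$.} Let $D$ be the central division algebra of degree three over $F_\infty$ which appears in Step~3, and $\CO_D$ its maximal order. We write $\det$ for the reduced norm, and $\ord$ for its valuation. Let $\Phi_\infty$ be the characteristic function of $\CO_D$ if $\chi_\infty$ is unramified. Otherwise, let it be $\chi_\infty^{-1} \circ \det$ on $\CO_D^\times$, and zero elsewhere. By equivariance under $\CO_D^\times$, there are functions $u, \hat{u}$ on $\BZ$ such that
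\[
\Phi_\infty(x) = \chi_\infty^{-1}(\det x) \, u(\ord x) \; , \qquad \widehat{\Phi}_\infty(x) = \chi_\infty(\det x) \, \hat{u}(\ord x)
\]
for $x \in D^\times$. We have
\[
\sum_j u(j) q^{-jd(s+1)} = L_\infty(s) \; , \qquad \sum_j \hat{u}(j) q^{-jd(2-s)} = L^\vee_\infty(s) \; .
\]
The first formula is immediate. The second is the local functional equation for the character $\chi_\infty \circ \det$ of $D^\times$, whose local factors are those of $\St \otimes \chi_\infty$ \cite[Sect.~4, Thm.~7.11]{GJ}; no sign intervenes, the degree of $D$ being odd. Comparing coefficients, we see that our claim is
\begin{equation} \label{claim}
\sum_j u(j) \, a_{m-jd} = q^{3m} \sum_j \hat{u}(j) \, b_{-m-jd} \qquad \text{for all } m \in \BZ \; .
\end{equation}
Here, $a_n$ is the cycle of quasi-isogenies $\CE \to \CE'$ whose matrix $g$ has degree $n$, with multiplicities $\Phi(g)\chi(\det g)$. Likewise, $b_n$ is the cycle of quasi-isogenies $\CE' \to \CE$ whose matrix $g$ has degree $n$, with multiplicities $\widehat{\Phi}(g)\chi^{-1}(\det g)$. \\

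\emph{Step 2: the bundle of homomorphisms.} Near $\Gamma$, all $\CE_i$ agree; there we drop the index, and view $t$ as an inclusion. Let $U \subset M$ be a dense open subset over which $\CE/\ta\CE$ and $\ta\CE/\CE(-\Gamma)$ are free. By \eqref{hom}, it suffices to prove \eqref{claim} on each connected component $B_0$ of $U \times U$. Let $\CE$ and $\CE'$ be the two elliptic sheaves over $B_0$.

As $i$ grows, Frobenius moves the support of $\CE_{i+1}/\CE_i$ cyclically through the $d$ sections of $\infty \times B_0$. Hence this support equals that of $\CE'_{i+m+1}/\CE'_{i+m}$, for all $i$, precisely when $m$ lies in a certain class $m_0$ modulo $d$. Assume that $m \equiv m_0$; the other values are dealt with in Step~5.

Let $\CH$ be the sheaf of maps $\CE_0 \to \CE'_m$ which send $\CE_i$ to $\CE'_{i+m}$ for all $i$. At each of the $d$ sections above $\infty$, this is the condition of respecting a full flag. Thus, $\CH$ is a vector bundle of rank nine, whose fibres have degree $3m - 3d$.

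Away from $\Gamma$, the maps $t$ identify $\ta\CH$ with $\CH$. Near $\Gamma$, let $\varpi$ be an equation of $\Gamma$. Locally, there is a basis $e_1,e_2,e_3$ of $\CE$ such that $\varpi e_1, e_2, e_3$ is a basis of $\ta\CE$, and similarly for $\CE'$. In such bases,
\[
\CH = \Mat_3(\CO) \; , \qquad
\ta\CH = \begin{pmatrix} \CO & \varpi\CO & \varpi\CO \\ \varpi^{-1}\CO & \CO & \CO \\ \varpi^{-1}\CO & \CO & \CO \end{pmatrix} .
\]
Therefore, $\CH \cap \ta\CH$ and $\CH + \ta\CH$ are vector bundles. The quotients of $\CH + \ta\CH$ by $\CH$ and by $\ta\CH$ are bundles of rank two on $\Gamma \cong B_0$. They are isomorphic to
\[
\mathcal{H}om \bigl( \CE/\ta\CE , \; \ta\CE'/\CE'(-\Gamma) \bigr) \quad \text{and} \quad \mathcal{H}om \bigl( \ta\CE/\CE(-\Gamma) , \; \CE'/\ta\CE' \bigr) \; ,
\]
and so are trivial by the choice of $U$.

Put $\CH^* := \CH^\vee \otimes \Omega^1_X$. Using the trace and $\omega$, we consider $\CH^*$ as a sheaf of meromorphic maps from $\CE'$ to $\CE$. Near $\Gamma$ it has the same description, with $\CE$ and $\CE'$ exchanged. \\

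\emph{Step 3: ad\`elic coordinates.} By Lang's theorem, the $t$-invariants in the completion of $\CH$ at a place $v$ form an \'etale local system on $B_0$, which generates that completion. At the finite places, we get $\Hom(T\CE,T\CE')$.

At $\infty$, we use the following standard facts \cite{D2}, \cite[Sect.~8]{LRS}, \cite[App.~B]{La}. Over an algebraically closed field, the completed chain $(\CE_i,t)$ is determined up to isomorphism by the support of $\CE_1/\CE_0$. Its ring of endomorphisms is the maximal order $\CO_D$ of a central division algebra $D$ of degree three over $F_\infty$. The trace and determinant of an endomorphism are its reduced trace and norm.

At a geometric point of $B_0$, choose an isomorphism $\alpha$ from the completed chain $(\CE_i)$ to the completed chain $(\CE'_{i+m})$, and representatives $\eta, \eta'$ of the level structures. Homomorphisms $h : \CE \to \CE'$ and $h' : \CE' \to \CE$ then have coordinates
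\[
x(h) := (\alpha^{-1} h , \; \eta'^{-1} h \eta) \; , \qquad y(h') := (h' \alpha , \; \eta^{-1} h' \eta')
\]
in $D \times \Mat_3(\BA_f)$. In these coordinates, the invariants in the completions of $\CH$ form the lattice $\Lambda := \CO_D \times \Mat_3(\widehat{A})$. Those of $\CH^*$ form the dual lattice with respect to $\psi(\tr xy)$. For a divisor $R$ on $X$, write $\Lambda(R)$ for the lattice belonging to $\CH(R)$. Since the discriminant of $\CO_D$ has valuation six,
\begin{equation} \label{volume}
\vol \Lambda(R) = q^{-3d + 9(1-g_X) + 9 \deg R} \; .
\end{equation}

\emph{Step 4: application of Proposition~\ref{poisson}.} Put $\Phi_\BA := \Phi_\infty \otimes \Phi$. Choose an effective divisor $R$ on $X$ so large that $\Phi_\BA$ is supported in $\Lambda(R)$ and invariant under $\Lambda(-R)$, and that
\[
H^1 \bigl( (\CF \cap \ta\CF)(R) \bigr) = 0 \; , \qquad H^0 \bigl( (\CF + \ta\CF)(-R) \bigr) = 0
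\]
on all fibres over $B_0$, for $\CF = \CH$ and $\CF = \CH^*$. Let $B \to B_0$ be a connected finite \'etale covering trivializing the local system of invariants of $\CH(R)/\CH(-R)$. Make the choices of Step~3 at a geometric point $b$ of $B$, and put $Q := \Lambda(R)/\Lambda(-R)$. Homomorphisms at other geometric points get coordinates by transport along a path in $B$. Their class in $Q$ does not depend on the path, and their finite component represents their matrix.

Denote by $V$ and $V'$ the direct images of $\CH(R)$ and $(\CH + \ta\CH)(R)$ on $B$. By the choice of $R$, they are sub-bundles of $Q_B$, their formation commutes with base change, and $V' = V + \ta V$. By Step~2, $V'/V$ and $V'/\ta V$ are trivial of rank $c = 2$. The rank of $V$ is
\begin{equation} \label{rank}
e = 3m - 3d + 9(1-g_X) + 9 \deg R \; .
\end{equation}

A point of $Z_x$ with values in a $B$-scheme is a section $h$ of $\CH(R)$ with image $x$. For such an $h$, the section $h - \ta h$ of $V'$ maps to zero in $Q_B$, so $h$ is a homomorphism. Conversely, a homomorphism which is a section of $\CH(R)$ has locally constant image in $Q$. Thus, $\coprod_{x \ne 0} Z_x$ represents the quasi-isogenies which are sections of $\CH(R)$. At a geometric point, the latter condition reads $x(h) \in \Lambda(R)$. By \eqref{degree} below, it means that the matrix of $h$ lies in a certain finite union $C$ of double cosets. Hence
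\[
\coprod_{x \ne 0} Z_x \longrightarrow \Isog(C) \times_{M \times M} B
\]
is a surjective closed immersion. Its target is smooth of pure dimension two, so it is an isomorphism.

By Serre duality, the residue pairing identifies $Q^\vee$ with the invariants of $\CH^*(R)/\CH^*(-R)$, and the annihilator of $V$ with the direct image of $\CH^*(R)$. The same argument therefore shows that the $Z^y$, $y \ne 0$, are smooth of pure dimension two, and that they represent the quasi-isogenies $\CE' \to \CE$ which are sections of $\CH^*(R)$.

Proposition~\ref{poisson} applies. The finite Fourier transform of $\Phi_\BA$ is $\widehat{\Phi}_\BA / \vol \Lambda(-R)$, and $|Q| \cdot \vol \Lambda(-R) = \vol \Lambda(R)$. From \eqref{volume} and \eqref{rank}, we get
\begin{equation} \label{adelic}
\sum_{x \ne 0} \Phi_\BA(x) \, [Z_x] = q^{3m} \sum_{y \ne 0} \widehat{\Phi}_\BA(y) \, [Z^y] \qquad \text{in } \ch_2(B) \otimes \BC \; .
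\end{equation}

\emph{Step 5: the multiplicities.} Consider the line bundle $\CL := \det \CE'_m \otimes (\det \CE_0)^{-1}$, of degree $m$. The zeroes and poles of the two maps $\det t$ cancel, so $\ta\CL \cong \CL$ on the whole of $X \times B$. Apply Lang's theorem to the direct images of the positive twists of $\CL$. It shows that $\CL$ comes from $X$, locally for the \'etale topology of $B$. In particular, its invariant rational sections form a local system of $F$-vector spaces of dimension one.

For a quasi-isogeny $h : \CE \to \CE'$, the determinant is such a section. For $h' : \CE' \to \CE$, it is an invariant rational section of $\CL^{-1}$. Hence there is an id\`ele $\nu$, independent of $h$ and $h'$, such that
\[
\nu \det x(h) \in F^\times \; , \qquad \nu^{-1} \det y(h') \in F^\times \; .
\]
Write $x(h) = (x_\infty,g)$ and $y(h') = (y_\infty,g')$. Computing the degrees of the divisors of $\det h$ and $\det h'$, we find
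\begin{equation} \label{degree}
\deg g = m - d \ord x_\infty \; , \qquad \deg g' = -m - d \ord y_\infty \; .
\end{equation}
Since $\chi$ is trivial on $F^\times$,
\begin{align*}
\Phi_\BA(x(h)) &= \chi(\nu) \, u(\ord x_\infty) \, \Phi(g) \, \chi(\det g) \; , \\
\widehat{\Phi}_\BA(y(h')) &= \chi(\nu) \, \hat{u}(\ord y_\infty) \, \widehat{\Phi}(g') \, \chi^{-1}(\det g') \; .
\end{align*}
Thus, the direct image of \eqref{adelic} on $B_0$ is \eqref{claim}, multiplied by $\chi(\nu)$ and by the degree of $B \to B_0$.

Finally, \eqref{degree} shows that over $B_0$, we always have $\deg g \equiv m_0$ and $\deg g' \equiv -m_0$ modulo $d$. For $m \not\equiv m_0$, both sides of \eqref{claim} are therefore zero on $B_0$.
\end{proof}

\section{A converse theorem for smooth modules}
\label{S4}

This section involves no geometry. Its goal is the following extension of \cite[Thm.~13.6]{JPS1}.

\begin{Thm} \label{converse}
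Let $\CV$ be a smooth representation of $G_f$ satisfying the functional equations. Then $\CV$ embeds into a product of representations $\Pi_f$, with $\Pi \in \CA$.
\end{Thm}

Denote by $\mathrm{N} \subset G$ the upper unipotent subgroup, and put $\theta(n) := \psi(n_{12} + n_{23})$. A \emph{Whittaker function}, on $G(F_v)$, $G_f$ or $G(\BA)$, is a function $W$ which is right invariant under an open compact subgroup, and satisfies $W(ng) = \theta(n) W(g)$. No growth or admissibility is required. Let $e_{ij}(y)$ be the elementary matrices, and $w_1$, $w_2$ the permutation matrices of $(12)$ and $(23)$. Put
\begin{align*}
k_W(a) &:= W \bigl( \diag(a,1,1) \bigr) \; , \\
k^\vee_W(a) &:= \int W \bigl( \diag(1,1,a^{-1}) \, w_2 \, e_{23}(y) \, w_1 \bigr) \, dy \; .
\end{align*}
Right translation by $e_{21}(z)$ multiplies the last integrand by $\psi(-yz)$. Therefore, $y$ is confined to a compact set depending only on the level of $W$. In the same way, one sees that $k_W(a)$ and $k^\vee_W(a)$ vanish unless $a$ lies in a compact subset of the additive group, again depending only on the level. At a place where $W$ is spherical and $\psi$ is unramified, these compact sets can be taken to be $\CO_v$. Multiplicative Haar measures give volume one to $\CO_v^\times$ and $G(\CO_v)$.

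Let $\rho$ be an irreducible generic representation of $G(F_v)$, $W$ an element of its Whittaker model, and $\mu$ a character of $F_v^\times$. Recall the local functional equation \cite[Sect.~4]{JPS1}, \cite[Thm.~2.7, Sect.~5.1]{JPS3}:
\begin{equation} \label{local}
\frac{\int k^\vee_W(a) \mu^{-1}(a) |a|^{-s} d^\times a}{L(1-s,\rho^\vee \otimes \mu^{-1})} = \varepsilon(s,\rho \otimes \mu,\psi_v) \, \frac{\int k_W(a) \mu(a) |a|^{s-1} d^\times a}{L(s,\rho \otimes \mu)} \; .
\end{equation}
Both sides are Laurent polynomials in $q^{-s}$, and the factors $L$ and $\varepsilon$ are those of \cite{GJ}.

\begin{Lem} \label{transfer}
Let $K_v \subset G(F_v)$ be an open compact subgroup. There is a Schwartz function $\Phi_v$ on $\Mat_3(F_v)$ such that for all $K_v$-invariant Whittaker functions $W$, all characters $\mu$ of $F_v^\times$, and all $n \in \BZ$,
\begin{align*}
\int_{v(\det g) = n} \Phi_v(g) W(g) \mu(\det g) |\det g|^2 dg &= \int_{v(a) = n} k_W(a) \mu(a) d^\times a \; , \\
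\int_{v(\det g) = n} \widehat{\Phi}_v(g) W(g^{-1}) \mu^{-1}(\det g) |\det g|^2 dg &= \int_{v(a) = n} k^\vee_W(a) \mu^{-1}(a) d^\times a \; .
\end{align*}
If $K_v = G(\CO_v)$ and $\psi_v$ is unramified, then the characteristic function of $\Mat_3(\CO_v)$ has this property.
\end{Lem}

\begin{proof}
For fixed $\mu$ and $n$, each identity is a linear relation between finitely many values of $W$. It thus asserts that $W$ is orthogonal to a certain $K_v$-invariant, $(\mathrm{N},\theta^{-1})$-equivariant function with compact support modulo $\mathrm{N}(F_v)$. Such a function is zero if it is orthogonal to the Whittaker models of all irreducible generic representations \cite[Sect.~3]{JPS2}. We may therefore assume that $W$ belongs to one of these models.

The left hand sides do not change if $W$ is averaged on the left over a small open compact subgroup, which turns $W$ into a matrix coefficient. They are therefore the coefficients of a pair of Godement--Jacquet integrals. These satisfy the same functional equation \eqref{local} as the right hand sides. Hence the first identity, for all $n$, implies the second.

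In the unramified case, the generating series of both sides of the first identity are $W(1)$ times the $L$-factor if $\mu$ is unramified, and zero otherwise. In general, let $\mathfrak{m} \subset \CO_v$ be the maximal ideal, and consider the set $\Omega$ of block matrices
\[
g = \begin{pmatrix} x & y \\ z & h \end{pmatrix} , \qquad x \in \mathfrak{m}^{-l} \; , \quad y \equiv 0 \; , \; z \equiv 0 \; , \; h \equiv 1_2 \pmod{\mathfrak{m}^l} \; .
\]
For invertible $g \in \Omega$,
\[
g = \begin{pmatrix} 1 & yh^{-1} \\ 0 & 1_2 \end{pmatrix} \begin{pmatrix} \det g & 0 \\ 0 & 1_2 \end{pmatrix} \begin{pmatrix} \det h^{-1} & 0 \\ z & h \end{pmatrix} .
\]
If $l$ is large enough in terms of $K_v$ and $\psi_v$, it follows that $W(g) = k_W(\det g)$, and also that $k_W$ is supported in $\mathfrak{m}^{-l}$. For fixed $y$, $z$ and $h$, the map $x \mapsto \det g$ is a measure preserving bijection of $\mathfrak{m}^{-l}$. As $|\det g|^3 dg$ is an additive Haar measure, a constant multiple of the characteristic function of $\Omega$ satisfies the first identity.
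\end{proof}

\begin{Prop} \label{cusp}
Let $(\pi,\CV)$ satisfy the functional equations, and let $\lambda$ be an $(\mathrm{N}(\BA_f),\theta)$-equivariant linear form on $\CV$. For $\xi \in \CV$, and $W_\infty$ in the Whittaker model of $\St$, put $W(g) := W_\infty(g_\infty) \lambda(\pi(g_f)\xi)$. Then
\[
\varphi(g) := \sum_{\gamma \in \mathrm{N}_2(F) \backslash \GL_2(F)} W \bigl( \diag(\gamma,1) \, g \bigr)
\]
is a cusp form on $G(F) F_\infty^\times \backslash G(\BA)$, with Whittaker coefficient $W$. Here, $\mathrm{N}_2 \subset \GL_2$ is the upper unipotent subgroup.
\end{Prop}

\begin{proof}
We first show that
\begin{equation} \label{voronoi}
\sum_{a \in F^\times} k_W(a) = \sum_{a \in F^\times} k^\vee_W(a) \; .
\end{equation}
Both sums are finite. Let $\xi$ be fixed by $\prod_v K_v$, and put $\Phi := \bigotimes_{v \ne \infty} \Phi_v$, with $\Phi_v$ as in Lemma~\ref{transfer}. Write $W_f(g) := \lambda(\pi(g)\xi)$. Applying the lemma at one place after the other, we get identities of formal series
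\begin{align*}
\lambda \bigl( Z(\Phi,\chi,s) \xi \bigr) &= \int_{\BA_f^\times} k_{W_f}(a) \chi(a) |a|^{s-1} d^\times a \; , \\
\lambda \bigl( Z^\vee(\Phi,\chi,s) \xi \bigr) &= \int_{\BA_f^\times} k^\vee_{W_f}(a) \chi^{-1}(a) |a|^{-s} d^\times a \; ;
\end{align*}
each coefficient involves only finitely many places. By \eqref{local}, the corresponding integrals of $W_\infty$ are $P \cdot L_\infty(s)$ and $P \cdot L^\vee_\infty(s)$, for one and the same Laurent polynomial $P$. Multiply the identity of Definition~\ref{defFE} by $P$, and take constant terms. Writing $\BA^1$ for the id\`eles of norm one, we obtain
\[
\int_{\BA^1} k_W(a) \chi(a) d^\times a = \int_{\BA^1} k^\vee_W(a) \chi^{-1}(a) d^\times a \; .
\]
Every character of the compact group $F^\times \backslash \BA^1$ is the restriction of some $\chi$. Fourier inversion on that group gives \eqref{voronoi}.

Next, put
\[
\varphi'(g) := \sum_{\gamma \in \mathrm{N}_2(F) \backslash \GL_2(F)} W \bigl( \diag(1,\gamma) \, g \bigr) \; .
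\]
The sums defining $\varphi$ and $\varphi'$ are locally finite. Indeed, on the support of $W$, the simple roots of the diagonal part in the Iwasawa decomposition stay in a compact subset of $\BA$. For $\varphi$, this leaves finitely many choices for the last row of $\gamma$, and then for $\det \gamma$. The case of $\varphi'$ is symmetric. Since $W$ is invariant under the central subgroup $F^\times$, the functions $\varphi$ and $\varphi'$ are left invariant under the rational points of the standard parabolic subgroups of types $(2,1)$ and $(1,2)$, respectively.

We claim that $\varphi = \varphi'$. Expand both functions along the group of the $e_{13}(x) e_{23}(y)$, whose characters are $\psi(\alpha x + \beta y)$, with $\alpha, \beta \in F$. The terms with $\alpha = 0$ add up to the integral over $x \in F \backslash \BA$. In both sums, only the upper triangular $\gamma$ survive that integration. In both cases, the result is
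\[
\sum_{a,b \in F^\times} W \bigl( \diag(a,b,1) \, g \bigr) \; .
\]
The characters with $\alpha \ne 0$ are permuted transitively by the rational Borel subgroup, which leaves $\varphi$ and $\varphi'$ invariant. It thus suffices to compare the coefficients for $(\alpha,\beta) = (1,0)$. Replacing $W$ by a right translate, we may do so at $g = w_1$.

For $\varphi$, the surviving $\gamma$ are those with last row $(1,0)$, and the coefficient is $\sum_a k_W(a)$. For $\varphi'$, they are those with $(\gamma^{-1})_{21} = 1$, which are represented by
\[
\gamma = \begin{pmatrix} 0 & 1 \\ a^{-1} & 0 \end{pmatrix} \begin{pmatrix} 1 & b \\ 0 & 1 \end{pmatrix} , \qquad a \in F^\times \; , \; b \in F \; .
\]
The sum over $b$ unfolds the integral over $y \in F \backslash \BA$, and the coefficient is $\sum_a k^\vee_W(a)$. Our claim follows from \eqref{voronoi}.

The two parabolic subgroups generate $G(F)$, so $\varphi$ is left invariant under $G(F)$. By construction, $\varphi$ has no constant term along the first, and $\varphi'$ has none along the second. The Whittaker coefficient of $\varphi$ is the term $\gamma = 1$.
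\end{proof}

\begin{proof}[Proof of Theorem~\ref{converse}]
The space of cusp forms on $G(F) F_\infty^\times \backslash G(\BA)$ is a direct sum of irreducible representations. Proposition~\ref{cusp} gives a $G(\BA)$-equivariant map from $\St \otimes \CV$ to that space. Therefore, the following holds.
\begin{enumerate}
\item[$(\ast)$] If $\CV$ satisfies the functional equations, and if some $\lambda$ as above is non-zero on the sub-representation generated by $\xi \in \CV$, then there is a morphism $\CV \to \Pi_f$, with $\Pi \in \CA$, which does not kill $\xi$.
\end{enumerate}

Assume first that $\CV$ is irreducible. It is then admissible, and a restricted tensor product $\bigotimes' \rho_v$. Let $\Xi_v$ be the standard module with Langlands quotient $\rho_v$. It has a non-zero Whittaker functional. For almost all $v$, it is generated by a spherical vector, on which that functional is non-zero. Thus, $\Xi := \bigotimes' \Xi_v$ has a non-zero Whittaker functional, and $\CV$ is its only irreducible quotient.

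By \cite[Sect.~2, 3]{J}, the Godement--Jacquet integrals of $\Xi_v \otimes \chi_v$ are polynomial multiples of $L(s,\rho_v \otimes \chi_v)$, and satisfy the same functional equation as those of $\rho_v \otimes \chi_v$. Hence any matrix coefficient of the pair $(Z,Z^\vee)$, on $\CV$ or on $\Xi$, is the product of a Laurent polynomial $P$ with the pair of formal Euler products
\[
\bigl( L(s,\CV \otimes \chi) \; , \; \varepsilon(s,\CV \otimes \chi,\psi) L(1-s,\CV^\vee \otimes \chi^{-1}) \bigr) \; .
\]
On $\CV$, a finite sum of such coefficients, for suitable functions $\Phi$, has $P = 1$. The functional equations for $\CV$ therefore imply those for $\Xi$. By $(\ast)$, applied to $\Xi$, we have $\CV \cong \Pi_f$ for some $\Pi \in \CA$. In particular, $\CV$ has a non-zero Whittaker functional.

Now let $\CV$ be arbitrary, and $\xi \in \CV$ non-zero. The sub-representation generated by $\xi$ has an irreducible quotient. By what was just proved, it has a non-zero Whittaker functional. Since $\mathrm{N}(\BA_f)$ is an increasing union of compact subgroups, taking $(\mathrm{N}(\BA_f),\theta)$-coinvariants is exact. The functional thus extends to $\CV$, and $(\ast)$ applies.
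\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{main}]
Let $f \in \FH_K$ satisfy (d). By Theorems~\ref{FE} and \ref{converse}, $f$ annihilates $\CV_K$. In particular, it annihilates the identity of $t_2(M_K)$. By Construction~\ref{module}, this means that $T(f) = 0$.
\end{proof}

\section{Applications: Chow motives for cusp forms, and Parshin's conjecture}
\label{S5}

We begin with the decomposition of $t_2(M_K)$. The \emph{realization} of a direct factor of $t_2(M_K)$ is the image of its projector in cohomology.

\begin{Thm} \label{motives}
There is a decomposition of Chow motives over $F$, with coefficients in $\bar{\BQ}$,
\[
t_2(M_K) \cong \bigoplus_{\Pi \in \CA \, , \; \Pi_f^K \ne 0} M(\Pi)^{\oplus \dim \Pi_f^K} \; ,
\]
with the following properties.
\begin{enumerate}
\item[(a)] The Hecke operators at the primes not dividing $N$ act on $M(\Pi)$ as the scalars by which they act on $\Pi_f^K$.
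\item[(b)] The realization of $M(\Pi)$ is the irreducible three-dimensional Galois representation $\sigma(\Pi)$.
\end{enumerate}
\end{Thm}

Laumon's theorem was recalled as a statement on virtual representations. For part~(b), we need to exclude cancellation.

\begin{Lem} \label{low}
For $\Pi \in \CA$, the $\FH_K$-module $\Pi_f^K$ is not a constituent of $H^0(M_K)$ or of $H^1(M_K)$.
\end{Lem}

\begin{proof}
Over a completed algebraic closure of $F_\infty$, the analytic space of $M_K$ is $G(F) \backslash (\Omega^3 \times G_f/K)$, where $\Omega^3 \subset \BP^2$ is Drinfeld's symmetric space \cite[Sect.~6]{D1}. Its components are quotients of $\Omega^3$ by lattices $\Delta \subset \mathrm{PGL}_3(F_\infty)$ acting freely. By Kazhdan's property~(T), $\Hom(\Delta,\BZ_\ell) = 0$. For $i \le 1$, the cohomology $H^i$ of a component, with coefficients in $\BZ_\ell$, therefore injects into the $\Delta$-invariants of $\varprojlim_n H^i(\Omega^3,\BZ/\ell^n)$.

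By \cite[Sect.~3]{SS} and \cite{dJP}, $H^i(\Omega^3,\BZ/\ell^n)$ is dual to a representation $\rho_i$ of $G(F_\infty)$ defined over $\BZ$. Here, $\rho_0$ is trivial, and $\rho_1$ is the space of locally constant functions on a projective plane over $F_\infty$, modulo constants. Over $\BC$, both are irreducible and different from $\St$. We obtain Hecke equivariant injections
\[
H^i(M_K) \hookrightarrow \Hom_{G(F_\infty)} \bigl( \rho_i , C^\infty(G(F) \backslash G(\BA) / K) \bigr) \; , \quad i = 0, 1 \; .
\]
If $\Pi_f^K$ were a constituent, there would be an eigenvector for the unramified Hecke operators, with the eigenvalues of $\Pi$. Its image consists of automorphic forms \cite[Sect.~5]{BJ}. We would get an automorphic representation with component $\rho_i$ at $\infty$, which agrees with $\Pi$ at almost all places. As $\Pi$ is cuspidal, such a representation is isomorphic to $\Pi$, by \cite[Thm.~4.4]{JS} and Langlands' supplement to \cite{BJ}. This contradicts $\rho_i \not\cong \St$.
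\end{proof}

\begin{proof}[Proof of Theorem~\ref{motives}]
The non-zero $\Pi_f^K$ are pairwise non-isomorphic simple $\FH_K$-modules. By Theorem~\ref{main}, the image of $T$ is therefore $\prod_\Pi \End(\Pi_f^K)$. Since $T$ is defined over $\BQ$, this algebra has a system of matrix units defined over $\bar{\BQ}$. Let $M(\Pi)$ be the image of a primitive idempotent of the factor of index $\Pi$. This gives the decomposition, and part~(a).

As $M_K$ is smooth and affine, $H^0_c$ and $H^1_c$ vanish. By Lemma~\ref{low} and Poincar\'e duality, $\Pi_f^K$ does not occur in $H^3_c$ or $H^4_c$. According to Laumon's theorem, its isotypic part in $H^2_c$ thus has the single constituent $\Pi_f^K \otimes \sigma(\Pi)$. Part~(b) follows from Lemma~\ref{occurs}.
\end{proof}

We turn to the special fibres. Let $\Fp \nmid N$ be a maximal ideal of $A$, with residue field $\kappa$ of order $q_\Fp$. The moduli problem defines a smooth affine model of $M_K$ over the local ring of $\Fp$ \cite[Sect.~5]{D1}. Denote its special fibre by $M_{K,\Fp}$, and the $q_\Fp$-Frobenius endomorphism of that fibre by $\Fr$.

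For $0 \le j \le 3$, let $T_j$ be the Hecke correspondence sending a Drinfeld module $\phi$ to the sum of the $\phi/H$, where $H$ runs through the $j$-dimensional $\kappa$-subspaces of $\phi[\Fp]$. Denote by $T_j(\Pi)$ its eigenvalue on $\Pi_f^K$, and put
\[
P_\Pi(x) := \sum_{j=0}^3 (-1)^j q_\Fp^{j(j-1)/2} \, T_j(\Pi) \, x^{3-j} \; .
\]
The roots of $P_\Pi$ are $q_\Fp$ times the Satake parameters of $\Pi_\Fp$ or of its contragredient. By the Ramanujan conjecture \cite[Thm.~VI.10]{Lf}, they have absolute value $q_\Fp$.

\begin{Thm} \label{parshin}
(a)~The endomorphism $\Fr$ of the Chow motive $t_2(M_{K,\Fp})$ is annihilated by the product of the $P_\Pi$, for $\Pi \in \CA$ with $\Pi_f^K \ne 0$. \\[0.1cm]
(b)~Let $S$ be a smooth, projective, geometrically connected surface over a finite subfield of $\bar{\kappa}$. Assume that over $\bar{\kappa}$, there is a dominant rational map from a component of $M_{K,\Fp}$ to $S$. Then $K_i(S)$ is a torsion group for $i \ge 1$, and it is finite for $i \ge 2$.
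\end{Thm}

\begin{proof}
(a): The closure of $T_j$ in the square of the model is finite over both factors. Denote its special fibre by $\bar{T}_j$. Base change of finite correspondences respects composition \cite[Sect.~9.4]{CD}.

Suppose that a polynomial in the $T_j$ is zero on $t_2(M_K)$. By \eqref{hom}, its class vanishes on $U \times U$, for a dense open $U \subset M_K$. Remove the closure of $M_K - U$ from the model. What remains meets $M_{K,\Fp}$ in a dense open subset. By specialization \cite[Sect.~20.3]{Fu} and \eqref{hom}, the same polynomial in the $\bar{T}_j$ is zero on $t_2(M_{K,\Fp})$. Theorem~\ref{main} therefore shows that $t_2(M_{K,\Fp})$, with complex coefficients, is a direct sum of motives on each of which the $\bar{T}_j$ act as the scalars $T_j(\Pi)$, for some $\Pi$. Since $\Fr$ commutes with all correspondences, it remains to verify the congruence relation
\begin{equation} \label{ES}
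\sum_{j=0}^3 (-1)^j q_\Fp^{j(j-1)/2} \, \Fr^{3-j} \circ \bar{T}_j = 0 \; .
\end{equation}

We recall the classical argument. An identity between finite correspondences can be checked on geometric generic points $\bar{\phi}$. These are ordinary \cite[Sect.~4, 5]{D1}. Lift $\bar{\phi}$ to a Drinfeld module $\phi$ over a valuation ring of generic characteristic. The kernel $C$ of reduction on $\phi[\Fp]$ is a line. Let $U_j(\bar{\phi})$ be the sum of the quotients of $\bar{\phi}$ by the $j$-dimensional subspaces $\bar{H}$ of $\phi[\Fp]/C$; thus, $U_{-1} = U_3 = 0$.

Let $H \subset \phi[\Fp]$ have image $\bar{H}$. The reduction of $\phi/H$ is $\bar{\phi}/\bar{H}$ if $C \not\subset H$, and $\Fr(\bar{\phi}/\bar{H})$ if $C \subset H$. A subspace $\bar{H}$ of dimension $j$ has $q_\Fp^j$ lifts of the first kind. Hence
\[
\bar{T}_j(\bar{\phi}) = q_\Fp^j \, U_j(\bar{\phi}) + \Fr \, U_{j-1}(\bar{\phi}) \; ,
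\]
and the sum \eqref{ES} telescopes.

(b): We follow Soul\'e's method \cite{So}. Rational $K$-theory injects under finite extensions of the base field $k$ of $S$. We may thus assume that $k$ contains $\kappa$, and that the rational map is defined over $k$. Its graph, composed with its transpose, is multiplication by the degree. Hence $t_2(S)$ is a direct factor of $t_2(M_{K,\Fp} \otimes k)$. By (a), the Frobenius of $t_2(S)$ is annihilated by a polynomial all of whose roots have absolute value $|k|$.

We have $K_i(S) \otimes \BQ = \bigoplus_j H^{2j-i}_{\mathcal{M}}(S,\BQ(j))$, and Frobenius acts on the term of index $j$ as multiplication by $|k|^j$ \cite{So,Ge}. Thus, $t_2(S)$ contributes nothing to the terms with $j \ne 1$. For $i \ge 1$, the term $j = 1$ is zero, as $k^\times$ is finite. The remaining direct factors of the motive of $S$ come from smooth projective curves, whose higher $K$-groups are torsion \cite{H}. This proves the first claim. The second follows, because the torsion of $K_i(S)$ is finite for $i \ge \dim S$ \cite[Thm.~7.8, Cor.~7.10]{GKR}.
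\end{proof}

\begin{Rem}
(a)~The proof of Theorem~\ref{parshin} does not use the Tate conjecture for $S$. An eigenvalue $|k|$ of Frobenius on $t_2(S)$ would only affect the term $j = 1$, which is known directly. \\[0.1cm]
(b)~Theorem~\ref{main} concerns Hecke correspondences only. We do not prove that the motives $M(\Pi)$ are finite-dimensional in the sense of \cite{Ki}.
\end{Rem}

Proposition~\ref{poisson} holds in any codimension. By contrast, the proof of Proposition~\ref{cusp} is particular to $\GL_3$: in higher rank, the known converse theorems require twists by cusp forms on larger groups than $\GL_1$. This leaves the following open.

\begin{Ques}
Let $r \ge 4$. Modulo rational equivalence, and after restriction to the square of a dense open subset, do the Hecke correspondences on the Drinfeld modular variety of rank $r$ satisfy the functional equations for twists by cusp forms on $\GL_n$, for $2 \le n \le r-2$?
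\end{Ques}

\end{document}
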